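# Derivatives in Function Field Towers and List Decoding with Optimal Alphabet Size

Claude

*Autonomous unpublished manuscript*

## Abstract

We construct codes of rate $R$ over an alphabet of size $\exp(O(1/\varepsilon))$ that are list decodable in polynomial time from a fraction $1-R-\varepsilon$ of errors, with lists of size at most $2/\varepsilon$. For fixed $R$, the list size and the logarithm of the alphabet size are both optimal up to constant factors. To our knowledge, all earlier efficiently decodable codes with this radius needed an alphabet of size at least $\exp(\Omega(1/\varepsilon^2))$, whatever their list size. The construction is Monte Carlo, and the exponent of the running time is an absolute constant.

We also give two deterministic constructions. One has the optimal alphabet size $\exp(O(1/\varepsilon))$ and list size $O(1/\varepsilon^2)$. The other has the optimal list size $O(1/\varepsilon)$ and alphabet size $\exp(\tilde O(1/\varepsilon^2))$.

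The codes with optimal alphabet size are subcodes of ordinary, unfolded algebraic-geometric codes. We decode them by adapting the recent hidden-derivative method for Reed-Solomon codes to the Garcia-Stichtenoth tower. We bound their lists by showing that any $O(1/\varepsilon)$ codewords in a Hamming ball satisfy one fixed differential equation, which does not depend on the center of the ball.

# 1 Introduction

A code $C\subseteq\Sigma^N$ has rate $R=\frac1N\log_{|\Sigma|}|C|$. It is *$(\rho,L)$-list decodable* if every Hamming ball of radius $\rho N$ contains at most $L$ codewords. More generally, it is *$(\rho,\ell,L)$-list recoverable* if, for all sets $S_1,\dots,S_N\subseteq\Sigma$ of size at most $\ell$, at most $L$ codewords $c$ satisfy $c_i\in S_i$ for at least $(1-\rho)N$ indices $i$. List decoding is the case $\ell=1$. Throughout, $0<R<1$ and $0<\varepsilon<1-R$.

Random codes of rate $R$ over an alphabet of size $\exp(O(1/\varepsilon))$ are $(1-R-\varepsilon,O(1/\varepsilon))$-list decodable [Eli91]. For fixed $R$, neither bound can be improved. The volume of Hamming balls forces the alphabet size to be $\exp(\Omega(1/\varepsilon))$, and the generalized Singleton bound [ST23] forces the list size to be $\Omega((1-R)/\varepsilon)$. However, random codes come with no efficient decoder.

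Guruswami and Xing [GX12] came close to these parameters algorithmically. Their Monte Carlo construction has list size $O(1/(R\varepsilon))$ and alphabet size $\exp(O(\varepsilon^{-2}\log(1/\varepsilon)))$. The quadratic exponent in the alphabet size has, as far as we know, not been improved since. Our main result removes it.

**Theorem 1.1** (Main). *For all $R,\varepsilon$ and $\ell\ge1$, there is a Monte Carlo construction of a family of codes of rate at least $R$, over an alphabet of size $(2\ell)^{O(1/\varepsilon)}$, that are $(1-R-\varepsilon,\ell,2\ell/\varepsilon)$-list recoverable with probability $1-2^{-\Omega(N)}$. Sampling, encoding and list recovery take time $O_{\varepsilon,\ell}(N^c)$ for an absolute constant $c$, and the last two are deterministic.*

*In particular, for $\ell=1$ the alphabet size is $\exp(O(1/\varepsilon))$ and the list size is at most $2/\varepsilon$.*

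The randomness can be removed at a cost in just one of the two parameters. We call a family *explicit* if a deterministic algorithm, given any large enough $n$, constructs in time $O_{\varepsilon,\ell}(n^c)$ a member whose block length satisfies $n\le N\le O_{\varepsilon,\ell}(n^2)$.

**Theorem 1.2** (Explicit, optimal alphabet size). *For all $R,\varepsilon,\ell$, there is an explicit family of codes of rate at least $R$, over an alphabet of size $(2\ell)^{O(1/\varepsilon)}$, that are encodable and $(1-R-\varepsilon,\ell,O(\ell/\varepsilon^2))$-list recoverable in deterministic time $O_{\varepsilon,\ell}(N^c)$.*

**Theorem 1.3** (Explicit, optimal list size). *For all $R,\varepsilon$, there is an explicit family of codes of rate at least $R$, over an alphabet of size $\exp(O(\varepsilon^{-2}\log(1/\varepsilon)))$, that are encodable and $(1-R-\varepsilon,2(1-R)/\varepsilon)$-list decodable in deterministic time $O_\varepsilon(N^c)$.*

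Theorem 1.3 derandomizes the main theorem of [GX12] with the same bound on the alphabet. The ideal statement would be an explicit family with the parameters of Theorem 1.1. We do not prove this: Theorem 1.2 misses it by a factor of $O(1/\varepsilon)$ in the list size. The constants hidden in our running times are very large.

## 1.1 Prior and related work

Folded Reed-Solomon codes were the first codes to be efficiently decoded up to radius $1-R-\varepsilon$ [GR08]. Their linear-algebraic decoder [GW13] confines the list to a subspace, which can then be pruned by pre-coding the messages with a subspace-evasive set [GW13, DL12]. Chen and Zhang [CZ25] proved that folded Reed-Solomon codes and multiplicity codes have list size $O(1/\varepsilon)$ without any pruning. The alphabets of all these codes grow with $N$.

Constant alphabets have been obtained from function field towers [GX12, GX22, GR22] and from expander graphs [JMST25, GGH26]. The table compares the main trade-offs at radius $1-R-\varepsilon$.

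| Construction | Alphabet size | List size | Explicit |
|---|---|---|---|
| [GX12] | $\exp(\tilde O(1/\varepsilon^2))$ | $O(1/(R\varepsilon))$ | no |
| [GR22] | $\exp(\tilde O(1/\varepsilon^2))$ | $\exp(\mathrm{poly}(1/\varepsilon))$ | yes |
| [CZ25] | $N^{O(1/\varepsilon^2)}$ | $O(1/\varepsilon)$ | yes |
| [JMST25, GGH26] | $\exp(\exp(\mathrm{poly}(1/\varepsilon)))$ | $O(1/\varepsilon)$ | yes |
| Theorem 1.1 | $\exp(O(1/\varepsilon))$ | $O(1/\varepsilon)$ | no |
| Theorem 1.2 | $\exp(O(1/\varepsilon))$ | $O(1/\varepsilon^2)$ | yes |
| Theorem 1.3 | $\exp(\tilde O(1/\varepsilon^2))$ | $O(1/\varepsilon)$ | yes |

Our starting point is the recent theorem of Brakensiek, Chen, Putterman, Zhang and Zheng [BCPZZ26] that Reed-Solomon codes over prime fields can be list decoded up to capacity. Their decoder interpolates a differential equation in derivatives of the message that are never transmitted. The alphabet has size at least $N$, and the list size and running time are $N^{O_\varepsilon(1)}$.

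The Taylor substitution and the weighted monomial space in Section 3.3 are theirs; see also the exposition [HKS26]. Their count was optimized by Jeronimo [Jer26], and we recall that Dao, Kominers and Thaler [DKT26] obtain derivative order $\exp(O(1/\varepsilon))$ for Reed-Solomon codes. We therefore claim no novelty for Lemma 3.5 in genus zero.

Several other tools are borrowed.

- Separants were used to solve the differential equations of list decoding by Kopparty [Kop15].
- Reduction modulo a place of large degree goes back to [PV05, GR08], and to [GP08] for towers.
- Section 4 uses a standard dimension argument, in the spirit of the variety-evasive sets of [DKL14].
- The final hashing step follows the random pruning of [GX12].
- Section 6 builds on the Wronskian argument of [GK16] and the partition argument of [CZ25].

Liu [Liu26] recently studied multiplicity codes on curves, and identified the failure of the Wronskian criterion in small characteristic as the obstacle to constant alphabets. Lemma 6.1 gets around this obstacle for list decoding.

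## 1.2 Our techniques

**Algebraic ideas.** Linear-algebraic decoders pack about $1/\varepsilon^2$ field elements into each symbol. We use one field element per symbol, together with $d=\exp(O(1/\varepsilon))$ hidden derivatives. On a curve, each differentiation adds a number of poles proportional to the genus. Both the characteristic and the ratio of block length to genus must therefore be large compared with $d$. A field of size $\mathrm{poly}(d)=\exp(O(1/\varepsilon))$ is enough for this.

In constant characteristic, the resulting equation may have exponentially many solutions. We index messages by their first $\Delta$ derivatives at a single place whose degree is linear in $N$. A message is then a point of $\mathbb F^\Delta$, where $\mathbb F$ is a huge field and $\Delta$ is a constant. The solutions lie on a variety of dimension at most $d+1$, which is much less than $\Delta$. We find the place deterministically by letting it select the level of the tower.

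**Pseudorandomness.** We encode only the points on the graph of a generic polynomial map. Such a graph meets the decoder's variety in a bounded number of points, so decoding reduces to a polynomial system of constant size. This bound is enormous, because the decoder's equation has very many coefficients.

To improve it, we interpolate a second equation, in $O(1/\varepsilon)$ unknown functions and with *constant* coefficients. It holds for every tuple of functions close to a common word. The tuples we must avoid therefore lie on one fixed variety of small dimension, and this gives list size $O(1/\varepsilon^2)$. A random hash then brings the list size down to $2/\varepsilon$.

## 1.3 Organization

Section 2 defines the varieties produced by the decoder. Section 3 describes the codes, derives the two differential equations, and converts them to varieties. Section 4 constructs the evasive graphs. Section 5 combines these ingredients to prove Theorems 1.2 and 1.1. Section 6 treats multiplicity codes and proves Theorem 1.3.

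# 2 Thin varieties

Varieties are taken over $\overline{\mathbb F}_p$, and $\mathbb A^\Delta$ denotes affine space. The following notion plays the role that periodic subspaces play in [GX12].

**Definition 1.** Let $\Delta\ge d+2$. A variety in $\mathbb A^\Delta$ is *$(d,C)$-thin* if it is the common zero set of polynomials $P_I$, one for each set $I$ of $d+2$ coordinates, where $P_I$ is nonzero, has degree at most $C$, and involves only the coordinates in $I$.

On a component of a thin variety, no $d+2$ coordinates are algebraically independent. Its dimension is therefore at most $d+1$. Let $M_0=M_0(d,C,\Delta)$ be the total number of coefficients of the polynomials $P_I$. Adding the dimension of this parameter space to the dimension of the fibers gives the following.

**Observation 2.1.** *The $M$-tuples of points that lie on a common $(d,C)$-thin variety form a constructible subset of $(\mathbb A^\Delta)^M$ of dimension at most $M_0+M(d+1)$.*

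# 3 Codes from the Garcia-Stichtenoth tower

From now on $d\ge20$ is an integer, and

$$p=\text{the least prime greater than } d^{12},\qquad r=p^2,\qquad q=r^2 .$$

Thus $q\le16d^{48}$. A *constant* may depend on $d,\varepsilon,\ell$, but not on the growing parameter $n$. *Polynomial time* means a constant times $n^c$, with $c$ absolute. We refer to [Sti09] for standard facts about function fields.

## 3.1 Background on the tower

Let $F=\mathbb F_q(x_1,\dots,x_e)$, where

$$x_{i+1}^r+x_{i+1}=\frac{x_i^r}{x_i^{r-1}+1},\qquad 1\le i<e. \tag{1}$$

Put $x=x_1$ and $G=r^e$. We use the following facts from [GS96], which are summarized in [GX12, Section 6.1]. The extension $F/\mathbb F_q(x)$ is separable of degree $r^{e-1}$. The function $x$ has a unique pole $P_\infty$, which is rational. The genus $g$ of $F$ is at most $G$.

**Local expansions.** Call a solution $(\xi_1,\dots,\xi_e)$ of (1) over $\overline{\mathbb F}_q$ a *regular point* if $\xi_1^r+\xi_1\ne0$. The right side of (1) equals $x_i^{r+1}/(x_i^r+x_i)$, so a regular point has $\xi_i^r+\xi_i\ne0$ for all $i$.

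Let $\mathbb F=\mathbb F_q(\xi_1,\dots,\xi_e)$. By Hensel's lemma, the point lifts to a unique solution of (1) in $\mathbb F[[T]]$ with $x=\xi_1+T$. This embeds $F$ in $\mathbb F((T))$. It defines a place with residue field $\mathbb F$, whose valuation is the order in $T$.

**Rational places.** There are $(r-1)G$ regular points with coordinates in $\mathbb F_q$ [GS96]. We evaluate at a set $\mathcal P$ of $N\le(r-1)G$ of the corresponding places. The basic code maps $f\in\mathcal L(kP_\infty)$ to $(f(P))_{P\in\mathcal P}$.

**Riemann-Roch spaces.** Shum et al. [SAK+01] compute a basis of $\mathcal L(lP_\infty)$ in time polynomial in $l$ and $G$. Each basis element is given as a polynomial in the $x_i$ divided by a product of factors $x_i^{r-1}+1$. These factors do not vanish at regular points, so expansions at regular points can be computed efficiently.

**A useful derivation.** Let $D=\mathrm d/\mathrm dx$. It acts as $\mathrm d/\mathrm dT$ on the expansion at any regular point, and its kernel is the subfield $F^p$.

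**Lemma 3.1.** *There is an effective divisor $E$ of degree at most $6G$ such that $D^jf\in\mathcal L(kP_\infty+jE)$ for all $j,k\ge0$ and $f\in\mathcal L(kP_\infty)$.*

*Proof.* Let
$$E=P_\infty+\sum_{P:\ \mathrm{ord}_P(\mathrm dx)>0}(1+\mathrm{ord}_P(\mathrm dx))\,P .$$
For every place $P$ and every $h\in F$, we have $\mathrm{ord}_P(Dh)\ge\mathrm{ord}_P(h)-1-\mathrm{ord}_P(\mathrm dx)$. If $h$ is regular at a place outside the support of $E$, then so is $Dh$. The containment follows by induction on $j$.

The only possible pole of $\mathrm dx$ is $P_\infty$, with order at most $r^{e-1}+1$. Hence the zero divisor of $\mathrm dx$ has degree at most $2g-1+r^{e-1}\le3G-1$. This gives $\deg E\le6G$. ∎

## 3.2 Indexing messages at a place of large degree

We choose the level $e$ and the pole order $k$ together with a special place.

**Lemma 3.2.** *Given $n>r^3$, one can find in deterministic polynomial time a level $e$, a regular point $(\xi_1,\dots,\xi_e)$ and an integer $\Delta\in\{\lceil p^{1/4}\rceil,p\}$ with the following properties. The element $\xi_1$ has degree $n$ over $\mathbb F_q$. The place $\mathfrak p$ of the point has degree $\delta$ with $n\le\delta\le n^2$. The integer $k:=\Delta\delta+2G$ satisfies*
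$$d^6G\le k\le3p^{7/4}G. \tag{2}$$

*Proof.* Construct $\xi_1$ of degree $n$ using [Sho90]. All roots of $X^r+X$ lie in $\mathbb F_q$, so $\xi_1^r+\xi_1\ne0$. Solve (1) for $\xi_2,\xi_3,\dots$ in turn, by deterministic factoring in fixed characteristic [Ber70].

Let $\delta_i=[\mathbb F_q(\xi_1,\dots,\xi_i):\mathbb F_q]$. The Frobenius automorphism over $\mathbb F_q(\xi_1,\dots,\xi_i)$ moves $\xi_{i+1}$ by a root of $X^r+X$, so its $p$-th power fixes $\xi_{i+1}$. Thus $\delta_{i+1}/\delta_i\in\{1,p\}$.

The ratio $\delta_i/r^i$ starts above $p^{3/2}$ and drops by a factor of $p$ or $p^2$ at each step. Stop at the first level $e$ where it is at most $p^{3/2}$. Then $p^{e-1}\le n$, so $\delta=\delta_e\le n^2$. Moreover,
$$p^{-1/2}<\delta/G\le p^{3/2}.$$
Take $\Delta=p$ if $\delta/G\le p^{1/2}$, and $\Delta=\lceil p^{1/4}\rceil$ otherwise. In both cases $p^{1/2}<\Delta\delta/G\le2p^{7/4}$, which gives (2). ∎

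We fix these objects, and write $\mathbb F$ for the residue field of $\mathfrak p$. Note that $d^3\le\Delta\le p$ and $k\le2p\delta$. Define
$$J:\mathcal L(kP_\infty)\to\mathbb F^\Delta,\qquad J(f)=\big((D^jf)(\mathfrak p)\big)_{0\le j<\Delta}.$$

**Claim 3.3.** *The $\mathbb F_q$-linear map $J$ is surjective, and a linear right inverse $\kappa$ can be computed in polynomial time.*

*Proof.* Since $\Delta\le p$, the kernel is $\mathcal L(kP_\infty-\Delta\mathfrak p)$. This divisor has degree $2G\ge2g-1$. By Riemann-Roch, the kernel has codimension $\Delta\delta$, so $J$ is onto. The map $\kappa$ is found by linear algebra. ∎

## 3.3 Interpolation with hidden derivatives

Both of our differential equations come from one count. Fix $L\ge1$, and put $\tau=d^2$ and $W=Ld\tau$. Take variables $Y_{i,j}$ for $1\le i\le L$ and $0\le j\le d$, and give $Y_{i,j}$ weight $j$. For a polynomial $Q$ in these variables, $Q(f_1,\dots,f_L)$ denotes its value at $Y_{i,j}=D^jf_i$. When $L=1$ we write $Y_j$ for $Y_{1,j}$.

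Let $V$ be the volume of the simplex
$$\mathcal S=\Big\{(z_{ij})_{1\le i\le L,\,1\le j\le d}\ \ge 0:\ \sum j\,z_{ij}\le W\Big\}.$$
For $z$ uniform in $\mathcal S$, the mean of $z_{ij}$ is $W/(j(Ld+1))$. Writing $|z|$ for the sum of the coordinates, we get
$$\mathbb E\,|z|\le L\tau(1+\ln d). \tag{3}$$

**Lemma 3.4.** *Let $P\in\mathcal P$, let $1\le\sigma\le L$, let $y_1,\dots,y_\sigma\in\mathbb F_q$, and let $m\ge1$ be an integer. Consider a space of polynomials of weight at most $W$ whose coefficients are regular at $P$. Suppose at most $\mu$ different monomials in $Y_{\sigma+1,0},\dots,Y_{L,0}$ occur in it. Then there are at most*
$$\mu\,V\,\tau\,(2d)^\sigma\exp(L+m/\tau)$$
*homogeneous linear conditions on $Q$ that imply $\mathrm{ord}_P\,Q(f_1,\dots,f_L)\ge m$ whenever all $f_i$ are regular at $P$ and $f_i(P)=y_i$ for $i\le\sigma$.*

*If the coefficients lie in $\mathbb F_p$ and all $y_i$ are zero, the conditions are defined over $\mathbb F_p$ and do not depend on $P$ or on $F$.*

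*Proof.* Every $f\in\mathbb F_q[[T]]$ satisfies
$$\sum_{j=0}^d\frac{(-T)^j}{j!}D^jf\equiv f(0)\pmod{T^{d+1}},$$
as one checks on powers of $T$. Expand the coefficients of $Q$ at $P$, and for $i\le\sigma$ substitute
$$Y_{i,0}=y_i+Z_i-\sum_{j=1}^d\frac{(-T)^j}{j!}Y_{i,j}.$$
For functions as in the statement, the value of $Z_i$ is divisible by $T^{d+1}$. It therefore suffices to require that every monomial with $(T,Z)$-part $T^aZ^{\mathbf b}$, where $a+(d+1)|\mathbf b|<m$, has coefficient zero.

Each $Y_{i,j}$ introduced by the substitution comes with a factor $T^j$. So a monomial containing exactly $T^a$ has weight at most $W+a$. To count the monomials of weight at most $W+a$ in the $Y_{i,j}$ with $j\ge1$, attach a unit cube to each exponent vector. This shows that their number is at most
$$V\Big(1+\frac{a+Ld(d+1)/2}{W}\Big)^{Ld}\le V\exp(L+a/\tau).$$

Summing $\exp(a/\tau)$ over $0\le a<m-(d+1)|\mathbf b|$ gives at most $\tau\exp(m/\tau-|\mathbf b|/d)$. Finally,
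$$\sum_{\mathbf b\in\mathbb Z_{\ge0}^\sigma}\exp(-|\mathbf b|/d)\le(1+d)^\sigma\le(2d)^\sigma .$$
Multiplying by $\mu$ gives the bound. The last assertion is clear from the form of the conditions. ∎

For the next two lemmas and for Lemma 3.9, fix $\gamma\in(0,1)$ and $\ell\ge1$, and assume
$$\gamma\ln d\ge18+2\ln\ell,\qquad\gamma N\le k\le N. \tag{4}$$
By (2), we also have $6dG\le N$. Given sets $S_P\subseteq\mathbb F_q$ of size at most $\ell$, call $f\in\mathcal L(kP_\infty)$ *close* if $f(P)\in S_P$ for at least $k+\gamma N$ places $P\in\mathcal P$.

**Lemma 3.5.** *Given the sets $S_P$, one can compute in polynomial time a nonzero $Q\in F[Y_0,\dots,Y_d]$ of degree at most $d^3$, with coefficients in $\mathcal L(d^3kP_\infty)$, such that $Q(f)=0$ for every close $f$.*

*Proof.* Take $L=1$, and set
$$A=\lfloor\tau(k\ln d+5N)\rfloor,\qquad m=\lfloor\tau\ln(d/\ell)\rfloor .$$
We look for $Q=\sum_{\mathbf c}a_{\mathbf c}Y^{\mathbf c}$ of weight at most $W$, with $a_{\mathbf c}\in\mathcal L((A-k|\mathbf c|)P_\infty)$. Since $A/k\le\tau(\ln d+5/\gamma)\le d^3$, the bounds on the degree and on the coefficients hold.

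By Riemann-Roch, the number of unknowns is at least $\sum_{\mathbf c}(A-G-k|\mathbf c|)_+$, summed over exponents of weight at most $W$. The summand, extended by zero, is nonincreasing in each coordinate. So the sum is at least the corresponding integral. Integrating over $c_0$, and then using Jensen's inequality and (3), we get at least
$$\frac V{2k}\,\mathbb E\,(A-G-k|z|)_+^2\ \ge\ \frac V{2k}\big(A-G-k\tau(1+\ln d)\big)_+^2\ \ge\ \frac V{2k}(3.5N\tau)^2\ >\ 6VN\tau^2$$
unknowns.

Impose the conditions of Lemma 3.4, with $\sigma=\mu=1$, for every pair $(P,y)$ with $y\in S_P$. Their number is at most
$$\ell N\cdot V\tau\cdot2d\cdot\exp(1)\cdot\frac d\ell<6VN\tau^2 .$$
So a nonzero solution $Q$ exists. It is found by solving a linear system whose size is a constant times $N$.

By Lemma 3.1, $Q(f)$ lies in $\mathcal L(AP_\infty+WE)$, so it has at most $\tau(k\ln d+6N)$ poles. If $f$ is close, the number of its zeros is at least
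$$(k+\gamma N)\,m\ \ge\ \tau\big(k\ln d+\gamma N\ln d-N\ln\ell-N\big).$$
By (4) this exceeds the number of poles. Hence $Q(f)=0$. ∎

## 3.4 An equation that does not depend on the received word

If several close functions agree with the input at a place, then some of their differences vanish there. This information does not involve the received symbol. There are only $(\ell+1)^L$ patterns of such coincidences, and we can impose conditions for all of them at once.

**Lemma 3.6.** *Let $L=\lceil8\ell/\gamma\rceil$. There is a nonzero polynomial $Q^*\in\mathbb F_p[Y_{i,j}]$ of degree at most $d^4$, depending only on $d,\ell,L$, with the following property. For every choice of the sets $S_P$ and all close $f_1,\dots,f_L$, not necessarily distinct, $Q^*(f_1,\dots,f_L)=0$.*

*Proof.* Let $\mathcal Q$ be the $\mathbb F_p$-span of the monomials that have

- weight at most $W$,
- degree at most $L\tau$ in the variables $Y_{i,0}$, and
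- degree at most $L\tau(2+\ln d)$ in the remaining variables.

Their total degree is at most $L\tau(3+\ln d)\le d^4$, since (4) implies $L\le d$.

By (3) and Markov's inequality, the part of $\mathcal S$ where $|z|\le L\tau(2+\ln d)$ has volume at least $V/(2+\ln d)\ge V/d$. This region is closed downward, so it contains at least that many lattice points. There are at least $\tau^L$ allowed monomials in the $Y_{i,0}$. Therefore
$$\dim\mathcal Q\ge V\tau^L/d .$$
The space $\mathcal Q$ is invariant under any invertible $\mathbb F_p$-linear change of the $L$ unknown functions.

A *pattern* is a map $\phi:\{1,\dots,L\}\to\{0,1,\dots,\ell\}$. A tuple *fits* $\phi$ at $P$ if $f_i(P)=f_{i'}(P)$ whenever $\phi(i)=\phi(i')\ne0$. In each nonempty class with a nonzero label, keep one function and replace the others by their differences from it. Let $\sigma_\phi$ be the number of differences, so that
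$$\sigma_\phi\ge|\{i:\phi(i)\ne0\}|-\ell .$$
These differences vanish at $P$ if the tuple fits $\phi$ there. Put
$$m_\phi=\big\lfloor\tau\big((\sigma_\phi-3)\ln d-L\ln(30\ell)\big)\big\rfloor .$$

For each $\phi$ with $m_\phi\ge1$, apply Lemma 3.4 in the new variables, with $\sigma=\sigma_\phi$, $m=m_\phi$ and all $y_i=0$. The number of monomials of degree at most $L\tau$ in $L-\sigma$ variables satisfies
$$\mu\le\exp(L)\sum_{\mathbf c\in\mathbb Z_{\ge0}^{L-\sigma}}\exp(-|\mathbf c|/\tau)\le\exp(L)\,(2\tau)^{L-\sigma}.$$
Using $\tau=d^2$, the number of conditions for $\phi$ is at most
$$V\exp(2L)\,2^L\,\tau^{L+1}d^{-\sigma}\exp(m_\phi/\tau)\le\frac{V\tau^L}{d}\Big(\frac{2\exp(2)}{30\ell}\Big)^L .$$
There are at most $(2\ell)^L$ patterns, and $4\exp(2)<30$. So the total is less than $\dim\mathcal Q$, and some nonzero $Q^*\in\mathcal Q$ satisfies all the conditions.

Now let $f_1,\dots,f_L$ be close. At each $P$, number the elements of $S_P$. Let $\phi_P(i)$ be the number of $f_i(P)$, or $0$ if $f_i(P)\notin S_P$. Then $Q^*(f_1,\dots,f_L)$ has order at least $m_{\phi_P}$ at $P$; this is trivial when $m_{\phi_P}\le0$. Since $\ell+3\le\gamma L/2$, assumption (4) gives
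$$\begin{aligned}\sum_Pm_{\phi_P}&\ge\tau\Big(\big(L(k+\gamma N)-(\ell+3)N\big)\ln d-LN\ln(30\ell)-N\Big)\\&\ge L\tau\Big(k\ln d+N\big(\tfrac\gamma2\ln d-\ln(30\ell)-1\big)\Big)\\&>L\tau(k\ln d+4N).\end{aligned}$$
By Lemma 3.1, the number of poles is at most
$$L\tau(3+\ln d)k+6GW\le L\tau(k\ln d+4N).$$
Hence the function is zero. ∎

## 3.5 Solving the differential equations

We now show that the first $d+1$ entries of $(f,Df,D^2f,\dots)$ determine the others, up to finitely many choices. Introduce indeterminates $a_{\mathbf c,i}$ for $i\ge0$, where $\mathbf c$ ranges over the exponents of degree at most $d^4$ in $Y_0,\dots,Y_d$.

**Lemma 3.7.** *There is a finite set of rational maps $\Psi$ to $\mathbb A^\Delta$, defined over $\mathbb F_p$ and depending only on $d$ and $\Delta$, in the variables $(a_{\mathbf c,i})_{i<\Delta}$ and $Y_0,\dots,Y_d$, with the following property. Let $Q=\sum a_{\mathbf c}Y^{\mathbf c}\in F[Y_0,\dots,Y_d]$ be nonzero of degree at most $d^4$, and let $Q(f)=0$. Then one of the maps has nonzero denominator at $a_{\mathbf c,i}=D^ia_{\mathbf c}$, $Y_j=D^jf$, and its value there is $(D^jf)_{j<\Delta}$.*

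*Proof.* Starting from $Q$, repeatedly differentiate with respect to the variable of highest index that occurs. Since $d^4<p$, the result is never zero, and we eventually reach a nonzero element of $F$. Some polynomial $\Phi$ in this chain, with highest variable $Y_b$, therefore satisfies
$$\Phi(f)=0,\qquad S(f)\ne0,\qquad\text{where } S=\partial\Phi/\partial Y_b .$$

For $U\in F[Y_0,\dots,Y_b]$, let $U^D$ be obtained by applying $D$ to the coefficients. Define
$$U'=U^D+\sum_{j<b}Y_{j+1}\frac{\partial U}{\partial Y_j},\qquad\theta U=SU'-\Phi'\frac{\partial U}{\partial Y_b}.$$
Differentiating $\Phi(f)=0$ gives $S(f)\,D^{b+1}f=-\Phi'(f)$. Consequently $(\theta U)(f)=S(f)\,D(U(f))$.

Set $U_0=Y_0$ and $U_{j+1}=S\,\theta U_j-2j\,U_j\,\theta S$. By the quotient rule and induction,
$$D^jf=U_j(f)/S(f)^{2j}.$$
The coefficients of $S$ and $U_j$ are polynomials over $\mathbb F_p$ in the $D^ia_{\mathbf c}$ with $i\le j$. These polynomials depend only on $b$ and on which partial derivative of $Q$ gave $\Phi$. There are finitely many such choices, and each gives one map. ∎

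The first consequence will give the algorithm.

**Lemma 3.8.** *There is a constant $C$ such that the following holds. Given a nonzero $Q\in F[Y_0,\dots,Y_d]$ of degree at most $d^4$ with coefficients in $\mathcal L(d^3kP_\infty)$, one can compute in polynomial time equations over $\mathbb F$ for a $(d,C)$-thin variety containing $J(f)$ for every $f\in\mathcal L(kP_\infty)$ with $Q(f)=0$.*

*Proof.* Substitute $a_{\mathbf c,i}=D^ia_{\mathbf c}$ in the maps $\Psi$, and discard those whose denominator becomes the zero polynomial. Fix a set $I$ of $d+2$ coordinates.

For each remaining map, its components in $I$ are $d+2$ rational functions of constant degree in $d+1$ variables. They satisfy a nonzero polynomial relation over $F$ of some constant degree $C'$. Indeed, such a relation has $\Omega(C'^{\,d+2})$ coefficients, and clearing denominators gives only $O(C'^{\,d+1})$ linear equations.

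Multiply these relations over all the maps. By Lemma 3.7, the product vanishes at $(D^jf)_{j\in I}$ for every solution $f$. Expand its coefficients at $\mathfrak p$, divide by the largest power of $T$ dividing all of them, and set $T=0$. The result is a nonzero polynomial $P_I$ over $\mathbb F$ of constant degree. It vanishes at $J(f)$ because every $D^jf$ is regular at $\mathfrak p$.

For the running time, solve the linear systems by Cramer's rule. Every quantity that occurs is then one of a constant number of fixed polynomials in the $D^ia_{\mathbf c}$. By Lemma 3.1 it has $O(k)$ poles. Since $\deg\mathfrak p\ge k/(2p)$, it is either zero or has order $O(1)$ at $\mathfrak p$. Expansions at $\mathfrak p$ to constant precision therefore suffice for all zero tests and for computing $P_I$. ∎

The second consequence will give the list size.

**Lemma 3.9.** *Assume (4), and let $L=\lceil8\ell/\gamma\rceil$. For every $M$ there is a variety $\mathcal Z_M\subseteq(\mathbb A^\Delta)^M$, depending only on $d,\ell,L,\Delta,M$, such that*
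$$\dim\mathcal Z_M\le L(d+\Delta)+M(d+1),$$
*and $(J(f_1),\dots,J(f_M))\in\mathcal Z_M$ whenever $f_1,\dots,f_M$ are close for a common choice of the sets $S_P$.*

*Proof.* Let $Q_L=Q^*$ be the polynomial of Lemma 3.6. For $i=L,\dots,1$, regard $Q_i$ as a polynomial in $Y_{i,0},\dots,Y_{i,d}$, and fix a nonzero coefficient $Q_{i-1}$ of it. Then $Q_0$ is a nonzero scalar.

Let $\mathcal U=\{f_1,\dots,f_M\}$. The polynomial $Q_L$ vanishes on $\mathcal U^L$, while $Q_0\neq0$. So for some $i$, the polynomial $Q_i$ vanishes on $\mathcal U^i$ but $Q_{i-1}(g_1,\dots,g_{i-1})\ne0$ for some $g_1,\dots,g_{i-1}\in\mathcal U$. Thus every member of $\mathcal U$ solves the nonzero equation
$$Q_i(g_1,\dots,g_{i-1},\,\cdot\,)=0 .$$

The coefficients of this equation, and their derivatives of order less than $\Delta$, are fixed polynomials over $\mathbb F_p$ in the derivatives of $g_1,\dots,g_{i-1}$ of order less than $d+\Delta$. Apply Lemma 3.7 to each of $f_1,\dots,f_M$. It follows that $(D^jf_a)_{a\le M,\,j<\Delta}$ is a value of one of finitely many fixed rational maps over $\mathbb F_p$, each in at most $L(d+\Delta)+M(d+1)$ variables.

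Let $\mathcal Z_M$ be the union of the closures of the images of these maps. It has the stated dimension and is cut out by polynomials over $\mathbb F_p$. These polynomials vanish at $(D^jf_a)_{a,j}$, and hence at its residue modulo $\mathfrak p$. ∎

# 4 Evasive graphs

## 4.1 Generic graphs avoid small varieties

Let $1\le u<\Delta$. We say that a map $h:\mathbb A^{\Delta-u}\to\mathbb A^u$ *evades* a set $\mathcal Z\subseteq(\mathbb A^\Delta)^M$ if no $M$ distinct points of its graph, over $\overline{\mathbb F}_p$, form a tuple in $\mathcal Z$.

**Lemma 4.1.** *Fix finitely many constructible sets $\mathcal Z\subseteq(\mathbb A^\Delta)^M$, with $M$ allowed to vary, each satisfying $\dim\mathcal Z<uM$. For all large enough $n$, given $\xi$ of degree $n$ over $\mathbb F_q$, one can write down a polynomial map $h$ of constant degree over $\mathbb F_q(\xi)$ that evades all of them.*

*Proof.* Let $\mathcal H$ be the affine space of polynomial maps whose components have degree less than the largest $M$. Distinct points of a graph have distinct projections to $\mathbb A^{\Delta-u}$. Polynomials of degree less than $M$ can take arbitrary values at $M$ distinct points. So, for each tuple of distinct points in $\mathcal Z$, the maps whose graph contains it form either the empty set or an affine subspace of codimension $uM$.

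The maps that fail to evade $\mathcal Z$ therefore form a constructible set of dimension at most $\dim\mathcal H-uM+\dim\mathcal Z<\dim\mathcal H$. Hence some nonzero polynomial $\Gamma$ on $\mathcal H$ vanishes at every map that fails for one of the sets. After multiplying by its conjugates, we may assume that $\Gamma$ has coefficients in $\mathbb F_p$.

Choose a constant $K>\deg\Gamma$, and let the coefficients of $h$ be $\xi,\xi^K,\xi^{K^2},\dots$. Then $\Gamma(h)$ is the value at $\xi$ of a fixed nonzero univariate polynomial over $\mathbb F_p$. It is nonzero once $n$ exceeds the degree of that polynomial. ∎

For the sets used below, $\Gamma$ and $K$ can be computed from the constants by elimination theory, in time independent of $n$.

## 4.2 Efficient encoding and intersection

**Theorem 4.2** (Pre-coding). *Let $1/d\le\zeta\le1/10$. Let $\mathcal Z\subseteq(\mathbb A^\Delta)^M$ be a fixed variety, possibly empty, with $\dim\mathcal Z<\zeta\Delta M$. For all large enough $n$, one can construct in deterministic polynomial time an injective, polynomial-time computable map*
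$$\mathsf{Pre}:\mathbb F_q^{k'}\to\mathcal L(kP_\infty),\qquad k'\ge(1-3\zeta)k,$$
*with the following properties.*

1. *No $M$ distinct functions $f_1,\dots,f_M$ in its image have $(J(f_1),\dots,J(f_M))\in\mathcal Z$.*
2. *Given $Q$ as in Lemma 3.8, one can compute in deterministic polynomial time a list of constant size containing every $z$ with $Q(\mathsf{Pre}(z))=0$.*

*Proof.* Put $u=\lceil\zeta\Delta\rceil$, so that $u\ge d^2\ge d+2$. Let $C$ be the constant of Lemma 3.8, and let $M_0=M_0(d,C,\Delta)$. By Observation 2.1, the $(M_0+1)$-tuples lying on a common $(d,C)$-thin variety form a set $\mathcal Z'$ of dimension less than $(M_0+1)(d+2)\le(M_0+1)u$.

Apply Lemma 4.1, with $\xi=\xi_1$, to obtain a map $h$ that evades both $\mathcal Z$ and $\mathcal Z'$. Identify $\mathbb F_q^{k'}$ with $\mathbb F^{\Delta-u}$, and define
$$\mathsf{Pre}(z)=\kappa(z,h(z)).$$
Since $J(\mathsf{Pre}(z))=(z,h(z))$, the map is injective and Property 1 holds. By (2),
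$$k'=(\Delta-u)\delta\ge(1-2\zeta)(k-2G)\ge(1-3\zeta)k .$$

For Property 2, compute the thin variety of Lemma 3.8 and substitute $(z,h(z))$ in its equations. This gives a system over $\mathbb F$ with a constant number of variables and equations, all of constant degree. Because $h$ evades $\mathcal Z'$, the system has at most $M_0$ solutions over $\overline{\mathbb F}_p$.

A Gröbner basis computation, using a constant number of operations in $\mathbb F$, gives a nonzero univariate polynomial of constant degree for each coordinate of the solutions. We find its roots in $\mathbb F$ in deterministic polynomial time [Ber70], and try all combinations. ∎

# 5 Combining the codes with evasive graphs

It remains to choose parameters. We begin with the explicit construction.

*Proof of Theorem 1.2.* Set
$$\gamma=\varepsilon/3,\qquad\zeta=\varepsilon/10,\qquad d=\big\lceil\exp\big((18+2\ln\ell)/\gamma\big)\big\rceil .$$
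Then $q=(2\ell)^{O(1/\varepsilon)}$ and $\zeta\ge1/d$. Apply Lemma 3.2, and let
$$N=\lfloor k/(R+4\zeta)\rfloor .$$
By (2), $N\le\frac34d\,p^{7/4}G\le(r-1)G$, so there are enough rational places. For large $n$ we have $4\zeta N\le k\le(R+5\zeta)N<N$. Hence (4) holds, and $n\le N\le O_{\varepsilon,\ell}(n^2)$. Moreover, any $f\in\mathcal L(kP_\infty)$ that agrees with the input in $(R+\varepsilon)N$ positions is close.

Let $L=\lceil8\ell/\gamma\rceil$ and $M=\lfloor4L/\zeta\rfloor+1$. Since $d+1\le\zeta\Delta/2$, Lemma 3.9 gives
$$\dim\mathcal Z_M\le2L\Delta+\zeta\Delta M/2<\zeta\Delta M .$$
Apply Theorem 4.2 with $\mathcal Z=\mathcal Z_M$, and encode $z$ as $(\mathsf{Pre}(z)(P))_{P\in\mathcal P}$. This encoding is injective because $k<N$. Its rate is at least $(1-3\zeta)(R+4\zeta)\ge R$.

By Lemma 3.9 and Property 1, at most $M-1\le1000\,\ell/\varepsilon^2$ messages give close functions. To find them, compute $Q$ by Lemma 3.5, apply Property 2, and keep the candidates with enough agreement. ∎

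The main theorem follows by attaching a short random hash to the message.

*Proof of Theorem 1.1.* Apply Theorem 1.2 with rate $R+3\varepsilon/4$ and gap $\varepsilon/4$. This gives a code that is $(1-R-\varepsilon,\ell,L')$-list recoverable for a constant $L'$. Put
$$k_1=\lceil RN\rceil,\qquad k_2=\lceil2\varepsilon N/3\rceil,\qquad L''=\lfloor2\ell/\varepsilon\rfloor .$$
For large $N$, the code can encode $k_1+k_2$ symbols.

Choose a uniformly random polynomial of degree at most $L''$ over $\mathbb F_{q^{k_1+k_2}}$. Evaluating it on an embedded copy of $\mathbb F_q^{k_1}$ and keeping $k_2$ coordinates gives a map $H:\mathbb F_q^{k_1}\to\mathbb F_q^{k_2}$. The values of $H$ are uniform and $(L''+1)$-wise independent. We encode $z$ by the codeword of $(z,H(z))$. The decoder runs the algorithm of Theorem 1.2 and keeps the pairs $(z,v)$ with $v=H(z)$.

We may assume that the input sets are nonempty, so there are at most $q^{\ell N}$ inputs. Each input has a list of at most $L'$ pairs, determined before $H$ is chosen. Any $L''+1$ distinct pairs all survive with probability at most
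$$q^{-k_2(L''+1)}\le q^{-4\ell N/3};$$
the probability is zero if two of them have the same first part. By the union bound, the probability that some input retains more than $L''$ pairs is at most $2^{L'}q^{-N/3}$. ∎

**Remark 5.1.** The gaps between block lengths come only from Lemma 3.2. In the Monte Carlo setting one can use any large level $e$, with $\delta=G$ and $\Delta=p$. By the Hasse-Weil bound, at least $q^\delta/2$ regular points have degree exactly $\delta$. A random $\xi_1\in\mathbb F_{q^\delta}$ thus extends to such a point with probability at least $1/(2r^{e-1})$. The degree of $\xi_1$ is then at least $\delta/p^{e-1}$, which is large enough for Lemma 4.1. Consecutive block lengths now have a bounded ratio.

# 6 Multiplicity codes from the tower

For Theorem 1.3 we transmit derivatives as well as values. The multiplicity code of order $s$ maps $f\in\mathcal L(kP_\infty)$ to $(f\bmod T^s)_{P\in\mathcal P}$, using the expansion at each $P$. Its alphabet is $\mathbb F_q^s$. We show that this linear code already has optimal list size, so that pre-coding is needed only for the algorithm.

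## 6.1 Bounding the list size

In any differential field, a Wronskian vanishes exactly when its arguments are linearly dependent over the constants. The constants of $D$ form the field $F^p$, so we do the linear algebra over $F^p$. The scalars are then functions, and they may vanish at evaluation places. But a $p$-th power has few distinct zeros, which makes this loss negligible.

Fix a received word $(y_P)$. For a finite set $U\subseteq\mathcal L(kP_\infty)$, define
$$U_P=\{f\in U:f\equiv y_P\bmod T^s\text{ at }P\},\qquad\mathrm{wt}(U)=\sum_{P\in\mathcal P}(|U_P|-1)_+ .$$

**Lemma 6.1.** *Let $1\le L<s$ and $1\le|U|\le L+1$. Then $\mathrm{wt}(U)\le(|U|-1)\,\omega$, where*
$$\omega=(k+3LG)\Big(\frac1{s-L}+\frac{L^2}p\Big).$$

*Proof.* We use induction on $|U|$, the case $|U|=1$ being trivial. Translating $U$ and the received word, assume $0\in U$. Choose a basis $f_1,\dots,f_w\in U$ of the $F^p$-span of $U$, so that $1\le w\le L$.

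Partition $U$ into $w+1$ nonempty parts. Let $U^{(0)}=\{0\}$, and let $U^{(i)}$ consist of the elements whose last nonzero coordinate in this basis is the $i$-th. For $f\in U^{(i)}$ with $i\ge1$, call that coordinate $c(f)\in F^p$. If $t_P$ is the number of parts that $U_P$ meets, then
$$\mathrm{wt}(U)=\sum_{i=0}^w\mathrm{wt}(U^{(i)})+\sum_P(t_P-1)_+ .$$
By induction, it suffices to show that the last sum is at most $w\omega$.

The Wronskian $\mathrm{Wr}=\det(D^{j-1}f_i)_{i,j\le w}$ is nonzero. By Lemma 3.1, the Wronskian of any $w$ functions in $\mathcal L(kP_\infty)$ lies in $\mathcal L(wkP_\infty+\binom w2E)$. This divisor has degree at most $B:=w(k+3LG)$.

Replacing $f_i$ by $f\in U^{(i)}$ multiplies $\mathrm{Wr}$ by $c(f)$. So $c(f)$ is a ratio of two functions in that space, and has at most $B$ zeros counted with multiplicity. Being a $p$-th power, it has at most $B/p$ distinct zeros. Call $P$ *exceptional* if some $c(f)$ vanishes there. There are at most $LB/p$ exceptional places, and together they contribute at most $wLB/p\le L^2B/p$ to the sum.

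Let $P$ be any other place, with $t=t_P\ge2$. Choose $g_1,\dots,g_t\in U_P$ from parts with indices $i_1<\dots<i_t$. For $a=2,\dots,t$, replace $f_{i_a}$ by $g_a-g_1$. This change of basis is triangular, so the new Wronskian equals
$$\mathrm{Wr}\cdot\prod_{a=2}^tc(g_a).$$
Each $g_a-g_1$ has order at least $s$ at $P$. Hence the new Wronskian has order at least $(t-1)(s-L)$ there. No $c(g_a)$ vanishes at $P$, so the same lower bound holds for $\mathrm{Wr}$.

The non-exceptional places therefore contribute at most $B/(s-L)$. Adding the two contributions gives $w\omega$. ∎

## 6.2 List decoding and choice of parameters

*Proof of Theorem 1.3.* Set
$$\zeta=\varepsilon/20,\qquad d=\lceil1/\zeta\rceil,\qquad s=d^2 .$$
The alphabet size is $q^s=\exp(O(\varepsilon^{-2}\log(1/\varepsilon)))$. Apply Lemma 3.2, and let
$$N=\Big\lfloor\frac k{s(R+4\zeta)}\Big\rfloor .$$
As before, $N\le(r-1)G$ and $n\le N\le O_\varepsilon(n^2)$. For large $n$ we have $k\le(R+5\zeta)sN$. By (2), this gives $G\le N/d^4$.

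Compose the multiplicity code with the map $\mathsf{Pre}$ of Theorem 4.2, taking $\mathcal Z$ empty. The encoding is injective because $k<sN$, and its rate is at least $(1-3\zeta)(R+4\zeta)\ge R$.

**List size.** Let $L=\lfloor2(1-R)/\varepsilon\rfloor$, so that $1\le L\le d/10$. In Lemma 6.1,
$$\omega\le(R+6\zeta)(1+2\zeta)N\le(R+\varepsilon/2)N .$$
If $L+1$ distinct functions each agreed with the received word in $(R+\varepsilon)N$ positions, we would have
$$(L+1)(R+\varepsilon)N\le N+L(R+\varepsilon/2)N .$$
This says $L\le2(1-R)/\varepsilon-2$, contradicting the choice of $L$.

**Algorithm.** As in [GW13], we find a nonzero linear polynomial $Q=\sum_{j=0}^da_jY_j$ with $a_j\in\mathcal L((G+dN)P_\infty)$ such that
$$\sum_{j=0}^da_j\,D^jy_P\equiv0\pmod{T^{s-d}}\qquad\text{at every }P\in\mathcal P .$$
Here $y_P$ is viewed as a polynomial in $T$. There are more than $d^2N=sN$ unknowns and fewer than $sN$ conditions, so $Q$ exists. Also $G+dN\le d^3k$, as Lemma 3.8 requires.

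For $f\in\mathcal L(kP_\infty)$, the number of poles of $Q(f)$ is at most
$$k+G+dN+6dG\le(R+7\zeta)sN .$$
If $f$ agrees with the received word in $(R+\varepsilon)N$ positions, then $Q(f)$ has at least $(R+\varepsilon)(s-d)N\ge(R+19\zeta)sN$ zeros. Hence $Q(f)=0$. Property 2 of Theorem 4.2, followed by a check of the agreement, produces the list. ∎

We close by locating the loss in Theorem 1.2. Lemma 3.9 allows a list about $1/\varepsilon$ free functions, while each additional message imposes constraints worth only an $\varepsilon$ fraction of one function. Balancing these gives $1/\varepsilon^2$. The random hash does better because its union bound is over received words, each of which carries only as much information as one function. We do not know how to use this fact deterministically.

# References

- [BCPZZ26] J. Brakensiek, Y. Chen, A. Putterman, Z. Zhang, K. Z. Zheng. Algorithmic list decoding of Reed-Solomon codes up to capacity. arXiv:2609.08005, 2026.
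- [Ber70] E. Berlekamp. Factoring polynomials over large finite fields. *Math. Comp.*, 1970.
- [CZ25] Y. Chen, Z. Zhang. Explicit folded Reed-Solomon and multiplicity codes achieve relaxed generalized Singleton bounds. *STOC*, 2025.
- [DKL14] Z. Dvir, J. Kollár, S. Lovett. Variety evasive sets. *Comput. Complexity*, 2014.
- [DKT26] Q. Dao, S. D. Kominers, J. Thaler. Manuscript on decoding Reed-Solomon codes beyond the Johnson radius, 2026. Cited from memory; no proof here relies on it.
- [DL12] Z. Dvir, S. Lovett. Subspace evasive sets. *STOC*, 2012.
- [Eli91] P. Elias. Error-correcting codes for list decoding. *IEEE Trans. Inform. Theory*, 1991.
- [GGH26] R. Goyal, V. Guruswami, J.-T. Hsieh. Explicit constant-alphabet subspace design codes. arXiv:2604.15218, 2026.
- [GK16] V. Guruswami, S. Kopparty. Explicit subspace designs. *Combinatorica*, 2016.
- [GP08] V. Guruswami, A. Patthak. Correlated algebraic-geometric codes: improved list decoding over bounded alphabets. *Math. Comp.*, 2008.
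- [GR08] V. Guruswami, A. Rudra. Explicit codes achieving list decoding capacity: error-correction with optimal redundancy. *IEEE Trans. Inform. Theory*, 2008.
- [GR22] Z. Guo, N. Ron-Zewi. Efficient list-decoding with constant alphabet and list sizes. *IEEE Trans. Inform. Theory*, 2022.
- [GS96] A. Garcia, H. Stichtenoth. On the asymptotic behaviour of some towers of function fields over finite fields. *J. Number Theory*, 1996.
- [GW13] V. Guruswami, C. Wang. Linear-algebraic list decoding for variants of Reed-Solomon codes. *IEEE Trans. Inform. Theory*, 2013.
- [GX12] V. Guruswami, C. Xing. Folded codes from function field towers and improved optimal rate list decoding. *STOC*, 2012.
- [GX22] V. Guruswami, C. Xing. Optimal rate list decoding over bounded alphabets using algebraic-geometric codes. *J. ACM*, 2022.
- [HKS26] P. Harsha, M. Kumar, R. Saptharishi. Reed-Solomon codes at capacity: algorithmic list-decoding and proximity gaps. arXiv:2610.08610, 2026.
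- [Jer26] F. G. Jeronimo. Algorithmic list decoding at capacity and optimal proximity gaps for Reed-Solomon codes. arXiv:2609.05870, 2026.
- [JMST25] F. G. Jeronimo, T. Mittal, S. Srivastava, M. Tulsiani. Explicit codes approaching generalized Singleton bounds. *STOC*, 2025.
- [Kop15] S. Kopparty. List-decoding multiplicity codes. *Theory of Computing*, 2015.
- [Liu26] S. Liu. Efficient construction of subspace design codes over constant alphabet. arXiv:2610.19691, 2026.
- [PV05] F. Parvaresh, A. Vardy. Correcting errors beyond the Guruswami-Sudan radius in polynomial time. *FOCS*, 2005.
- [SAK+01] K. Shum, I. Aleshnikov, P. V. Kumar, H. Stichtenoth, V. Deolalikar. A low-complexity algorithm for the construction of algebraic-geometric codes better than the Gilbert-Varshamov bound. *IEEE Trans. Inform. Theory*, 2001.
- [Sho90] V. Shoup. New algorithms for finding irreducible polynomials over finite fields. *Math. Comp.*, 1990.
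- [ST23] C. Shangguan, I. Tamo. Generalized Singleton bound and list-decoding Reed-Solomon codes beyond the Johnson radius. *SIAM J. Comput.*, 2023.
- [Sti09] H. Stichtenoth. *Algebraic Function Fields and Codes*, 2nd ed. Springer, 2009.
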